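\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{problem}{Problem}
\newtheorem{thmA}{Theorem}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cal}{\mathcal{C}al}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{Von Neumann algebras as Calkin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a von Neumann algebra with separable predual is isomorphic to the Calkin algebra $\LL(X)/\K(X)$ of a reflexive Banach space $X$ if and only if it is finite and of type~I. In particular $L_\infty[0,1]$ is a Calkin algebra. This is witnessed by a reflexive Banach function space on which every operator is a multiplication plus a compact operator. In the opposite direction, no separable Banach space has a Calkin algebra isomorphic to $\LL(\ell_p)$, $1\le p<\infty$, or to an infinite von Neumann algebra, and $\LL(\ell_1)$ is not the Calkin algebra of any Banach space.
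\end{abstract}

\maketitle

\section*{Introduction}

A unital Banach algebra is called a Calkin algebra if it is isomorphic to $\Cal(X)=\LL(X)/\K(X)$ for some Banach space $X$. Here $\LL(X)$ and $\K(X)$ are the bounded and the compact operators on $X$, and scalars are complex. After S.~A.~Argyros and R.~G.~Haydon showed in \cite{AH} that the scalar field is a Calkin algebra, M.~Tarbard \cite{T} asked which algebras occur and what can prevent an algebra from occurring. We study both questions for von Neumann algebras and for the algebras of operators on classical spaces.

Much is known about the first question. P.~Motakis, D.~Puglisi, and A.~Tolias \cite{MPT} realized the scalar-plus-compact diagonal operators of an arbitrary Schauder basis, and they raised the problem of realizing larger algebras such as $\ell_\infty$. Later examples include $C(K)$ for compact metric $K$ \cite{M}, infinite dimensional reflexive algebras \cite{MP}, and the unitization of $\K(c_0)$ \cite{MPu}. The result closest to ours is due to R.~Liu and J.~Shen \cite{LS}, who realized the bounded inverse limits of sequences of finite dimensional algebras. Among von Neumann algebras this covers the countable products of matrix algebras. These constructions all use the Bourgain--Delbaen method.

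Less is known about the second question. B.~Horv\'ath and T.~Kania \cite{HoK} showed by counting that some algebras of density continuum are not Calkin algebras of separable spaces. A.~Acuaviva and P.~Acuaviva \cite{AA} built an algebra that is not a Calkin algebra at all, with separable spaces being excluded by its size. This leaves undecided the most familiar non-separable algebras, such as $L_\infty[0,1]$, $\LL(\ell_2)$, and the factors of types II and III. Our main result is the following classification.

\begin{thmA}\label{A}
For a non-zero von Neumann algebra $\M$ with separable predual the following are equivalent.
\begin{itemize}
\item[(i)] $\M$ is finite and of type I.
\item[(ii)] $\M$ acts on a separable reflexive space $\X$ so that $\LL(\X)=\M\oplus\K(\X)$ and the induced isomorphism $\M\to\Cal(\X)$ is isometric.
\item[(iii)] $\M$ is isomorphic to the Calkin algebra of a reflexive space.
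\item[(iv)] $\M$ is isomorphic to the Calkin algebra of a separable space that is complemented in its bidual.
\end{itemize}
\end{thmA}

For $\M=L_\infty[0,1]$ the space is a Banach lattice. It has the non-atomic counterpart of the diagonal-plus-compact property of \cite[Problem 2]{MPT}.

\begin{thmA}\label{B}
There is a separable reflexive Banach function space on $[0,1]$ on which every bounded operator is the sum of a multiplication operator and a compact operator. No infinite sequence of non-zero disjoint functions spans a complemented subspace of it.
\end{thmA}

The last assertion answers negatively the question, considered in \cite{FHSTT}, of whether every reflexive Banach lattice has a complemented disjoint sequence. For infinite von Neumann algebras the obstruction needs no assumption on the bidual.

\begin{thmA}\label{C}
Let $X$ be a separable Banach space. If $\Cal(X)$ is isomorphic to a von Neumann algebra, then that algebra is finite. Moreover, $\Cal(X)$ is not isomorphic to $\LL(Z)$ for any space $Z$ with a complemented copy of $c_0$ or of some $\ell_p$, $1\le p<\infty$.
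\end{thmA}

This applies to $\LL(\ell_2)$, $\LL(L_p)$, and $\LL(C[0,1])$. For $p=1$ separability can be dropped. We thus obtain a classical algebra, of cardinality continuum, that is not a Calkin algebra.

\begin{thmA}\label{D}
If $Z$ has a complemented copy of $\ell_1$, then $\LL(Z)$ is not isomorphic to the Calkin algebra of any Banach space.
\end{thmA}

Two cases remain open: algebras of type II$_1$ on separable spaces that are not complemented in their biduals, and general non-separable spaces. We return to them in Section \ref{problems}.

The obstructions come from the existence of infinite block diagonal sums in the algebra. A Baire category argument turns these into a lifting that is almost linear and almost multiplicative on remote corners. This strategy is borrowed from the rigidity theory of corona algebras \cite{F,MV}. From such a lifting we extract a complemented copy of $\ell_p$ in $X$, which carries too many operators.

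The construction does not use the Bourgain--Delbaen method. The norm of $x\in\X$ is the $\ell_2$-norm of a sequence $N(x)=(N_j(x))_j$ of $\M$-invariant seminorms. These are defined by special sequences, following B.~Maurey and H.~P.~Rosenthal \cite{MR} and W.~T.~Gowers and Maurey \cite{GM1,GM2}. The usual weights are replaced by the almost orthogonal subsets of $\ell_2$ of E.~Odell and Th.~Schlumprecht \cite{OS}, applied to $N(x)$. As a result, exact pairs can be built from every bounded sequence that tends to zero locally, with no need to renormalize. This is why the error terms are compact and not merely strictly singular. Oscillating sequences, which are unavoidable when the centre is non-atomic, are handled by making $\X$ close to $L_\infty$.

The paper has two independent parts. Section \ref{obstructions} contains the negative results. In Section \ref{definition} we define $\X$, and in Section \ref{calkin} we identify its Calkin algebra by assuming two later results. Section \ref{vanishing} gives the basic estimates and reflexivity, Section \ref{dependent} constructs dependent sequences, and Section \ref{operators} describes the operators on $\X$. For standard facts on von Neumann algebras we refer to \cite{Ta}.

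\section{Obstructions to being a Calkin algebra}\label{obstructions}

\subsection{Corners and complemented subspaces}
In this section $E$ is $c_0$ or $\ell_p$, $1\le p<\infty$. We use the theorem from \cite{GMF} that the identity of $E$ factors through every non-compact operator on $E$. In particular, $\Cal(E)$ is simple. A corner of an algebra $A$ is a subalgebra $eAe$ with $e$ idempotent. Idempotents of $\Cal(X)$ lift to projections by the Riesz functional calculus. Hence the corners of $\Cal(X)$ are, up to isomorphism, the Calkin algebras of the complemented subspaces of $X$.

\begin{lem}\label{corner}
If $X$ has a complemented copy of $E$, then $\Cal(X)$ is isomorphic neither to a von Neumann algebra nor to an algebra $\LL(Z)$.
\end{lem}

\begin{proof}
The corner $\Cal(E)$ is simple and infinite dimensional. A corner of $\LL(Z)$ has the form $\LL(Z_0)$, which is simple only if $Z_0$ is finite dimensional. An idempotent of a von Neumann algebra is similar to a projection, so its corner is isomorphic to a von Neumann algebra. There, the left annihilator of any set is generated by a single element. However, $\Cal(E)$ has cardinality $\mathfrak c$. An almost disjoint family provides $\mathfrak c$ orthogonal non-zero idempotents in it, and the subsets of this family have $2^{\mathfrak c}$ different left annihilators.
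\end{proof}

\begin{lem}\label{criterion}
Let $(x_i)_i\subset X$ and $(f_i)_i\subset X^*$ satisfy $\inf_i|f_i(x_i)|>0$ and
\[
\Big\|\sum_ih_ix_i\Big\|\le C\|h\|_E,\qquad \Big\|\sum_ih_if_i\Big\|\le C\|h\|_{E^*}
\]
for all finitely supported real $h$. If $E=c_0$, assume that $X$ is separable. Then $X$ has a complemented copy of $E$.
\end{lem}

\begin{proof}
For $E=\ell_p$ the two sequences define operators $\ell_p\to X\to\ell_p$. The diagonal of their composition does not tend to zero, so it is not compact, and the identity of $\ell_p$ factors through $X$. For $E=c_0$ use the theorems of Bessaga--Pe\l czy\'nski and Sobczyk.
\end{proof}

The next observation deals with non-separable spaces. The idea of forcing a map into $\ell_1$ in such a space appears in \cite{AA}.

\begin{prp}\label{nonseparable}
Let $X$ be non-separable and $E=\ell_p$. Let $s_i,t_i\in\Cal(X)$ satisfy $t_is_i=1$, $\|\sum h_is_i\|\le C\|h\|_E$, and $\|\sum h_it_i\|\le C\|h\|_{E^*}$ for finitely supported real $h$. If $p=1$, or $X$ is reflexive, or $|X|>\mathfrak c$, then $X$ has a complemented copy of $\ell_p$.
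\end{prp}

\begin{proof}
Take bounded sequences of lifts $S_i$, $T_i$. For each finitely supported rational $h$ choose compact operators $K_h$, $K'_h$ with
\[
\Big\|\sum h_iS_i-K_h\Big\|\le2C\|h\|_E,\qquad\Big\|\sum h_iT_i-K_h'\Big\|\le2C\|h\|_{E^*}.
\]
Together with the operators $T_iS_i-I$ these form a countable family of compact operators. Let $X_0$ be the closed span of their ranges, which is separable, and let $Y$ be their common kernel. Countably many functionals separate the points of $X/Y$. Thus $|X/Y|\le\mathfrak c$, and $X/Y$ is separable if $X$ is reflexive. In the last two cases we may therefore pick $x\in Y\setminus X_0$. If $p=1$ pick any $x\notin X_0$. Take $f\in X_0^\perp$ with $f(x)=1$ and apply Lemma \ref{criterion} to $x_i=S_ix$ and $f_i=f\circ T_i$.
\end{proof}

\subsection{Approximate liftings}
Let $X$ be separable and infinite dimensional and let $(p_n)_n$ be pairwise orthogonal idempotents in $\Cal(X)$. For finite $G\subset\N$ put $p_G=\sum_{n\in G}p_n$. An element $a$ is \emph{carried} by a finite interval $I$ if $a=p_Iap_I$. Let $D\subset\Cal(X)$ be a countable set that contains every $p_G$, including $0$, and each member of which is carried by some interval. Let $D_m$ consist of the members carried by an interval in $(m,\infty)$. We assume the following.
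\begin{itemize}
\item[(A)] If $b\in\Cal(X)$ and $bp_n=0$ for all $n$, then $b=0$.
\item[(B)] Let $z=(I_k,a_k)_k$, where $I_1<I_2<\cdots$ are finite intervals partitioning $\N$ and $a_k\in D$ is carried by $I_k$. Then there is $\sigma(z)\in\Cal(X)$ with $\sigma(z)p_{I_k}=a_k$ for all $k$.
\end{itemize}
By (A), the element $\sigma(z)$ is unique and $p_{I_k}\sigma(z)=a_k$.

\begin{prp}\label{lifting}
There are $m_0\in\N$, $C\ge1$, an infinite set $S\subset\N$, lifts $\Psi(a)$ of the elements $a\in D_{m_0}$ with $\Psi(0)=0$, and operators $Q_l$, $l\ge m_0$, all of norm at most $C$, with the following property. For every $\e>0$ and finite $\Lambda\subset\Q$, and all sufficiently large $m$, we have $\|AK\|\le\e$ whenever
\[
A\in\{\Psi(c):c\in D_m\}\cup\{Q_l:l\ge m\}
\]
and $K$ is one of the following operators:
\begin{itemize}
\item[(a)] $\Psi(\la a+b)-\la\Psi(a)-\Psi(b)$, where $\la\in\Lambda$ and $a,b,\la a+b\in D_m$,
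\item[(b)] $\Psi(ab)-\Psi(a)\Psi(b)$, where $a,b,ab\in D_m$,
\item[(c)] $Q_l\Psi(a)-\Psi(a)$, where $l\ge m$, $a\in D_m$, and $a=p_Ga$ for some finite $G\subset S\cap(l,\infty)$.
\end{itemize}
\end{prp}

\begin{proof}
Fix finite dimensional spaces $\{0\}=F_0\subset F_1\subset\cdots$ with dense union in $X$ and put $\|K\|_n=\sup_{\|x\|\le1}\dist(Kx,F_n)$. Then $K$ is compact precisely when $\|K\|_n\to0$. The strong operator topology makes $\LL(X)$ a standard Borel space. The algebraic operations, the functions $\|\cdot\|_n$, and the set $\K(X)$ are Borel.

\emph{Step 1: a measurable lifting.} Let $R$ be the countable $\Q$-algebra generated by $D$, with the discrete topology. The set
\[
\{(y,T)\in R^\N\times\LL(X):[T]p_n=y_n\text{ for all }n\}
\]
is Borel. By the Jankov--von Neumann theorem \cite[18.1]{Ke} it has a selector that is measurable for the $\sigma$-algebra generated by the analytic sets. By (A) this assigns a lift $\Phi(b)$ to each $b$ such that all $bp_n$ lie in $R$. If $b(z)$ depends on a point $z$ of a Polish space and every $b(z)p_n$ is locally constant in $z$, then $\Phi(b(z))$ is Baire measurable.

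Let $\mathcal P$ be the Polish space of all sequences $z$ as in (B), with the product of discrete topologies. For $\mathbf z=(z_1,z_2,z_3)\in\mathcal P^3$ write $\sigma_i=\sigma(z_i)$ and define the compact operators
\begin{align*}
K_\la(\mathbf z)&=\la\Phi(\sigma_1)+\Phi(\sigma_2)-\Phi(\sigma_3)-\Phi(\la\sigma_1+\sigma_2-\sigma_3),\quad\la\in\Q,\\
K_*(\mathbf z)&=\Phi(\sigma_1)\Phi(\sigma_2)-\Phi(\sigma_3)-\Phi(\sigma_1\sigma_2-\sigma_3).
\end{align*}
Fix a dense sequence $(x_k)_k$ in $X$. The countably many functions $\|\Phi(\sigma_i)\|$, $\Phi(\sigma_i)x_k$, $\|K_\la(\mathbf z)\|_n$, and $\|K_*(\mathbf z)\|_n$ are Baire measurable. Hence their restrictions to some comeager set $\mathcal C\subset\mathcal P^3$ are continuous.

Write $z\sim z'$ if $z'$ arises from $z$ by replacing an initial segment with another one covering the same interval. Such replacements are given by countably many homeomorphisms between open sets. Therefore there is $(w_1,w_2,w_3)$ such that $\mathbf z\in\mathcal C$ whenever $z_i\sim w_i$ for $i=1,2,3$. We may also assume that $w_1$ has infinitely many terms of the form $(\{n\},0)$.

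\emph{Step 2: differences.} An \emph{$(i,m)$-lift} of $a\in D_m$ is an operator $\Phi(\sigma(z'))-\Phi(\sigma(z))$, where $z\sim z'\sim w_i$, $\sigma(z')-\sigma(z)=a$, and both $z$ and $z'$ contain all terms of $w_i$ whose intervals lie in $[1,m]$. Such lifts exist. Indeed, if $I\subset(m,\infty)$ carries $a$, delete the terms of $w_i$ that meet $I$, insert $(I,0)$ or $(I,a)$ respectively, and fill the gaps with zero terms. We call this the standard lift over $I$.

As $m\to\infty$, the points $z,z'$ tend to $w_i$. By continuity on $\mathcal C$, the $(i,m)$-lifts are bounded by some $C\ge1$ for $m\ge m_0$. They also tend to zero strongly, uniformly in all choices.

Call a family of operators, depending on $m$ and on further choices, \emph{negligible} if it is uniformly bounded for large $m$ and for each $\de>0$ there is $n$ such that $\|K\|_n\le\de$ for all its members when $m$ is large. By continuity on $\mathcal C$, the values of $K_*$, or of a fixed $K_\la$, at triples of points as above are negligible. If $A_1,A_2,A_3$ are $(1,m)$-, $(2,m)$-, and $(3,m)$-lifts of $a$, $b$, and $\la a+b$, then
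\[
\la A_1+A_2-A_3=K_\la(\mathbf z')-K_\la(\mathbf z)
\]
is negligible. Taking $\la=1$ and $a=0$ or $b=0$, we see that any two lifts of the same element of $D_m$, for any values of $i$, differ by a negligible operator.

Next let $A_1,A_2,A_3$ be the standard lifts of $a$, $b$, $ab$ over a common interval. Then $\sigma(z_1)b=a\sigma(z_2)=0$. Hence $\sigma_1\sigma_2-\sigma_3$ takes the same value at the four triples below, and
\[
A_1A_2-A_3=K_*(z_1',z_2',z_3')-K_*(z_1',z_2,z_3)-K_*(z_1,z_2',z_3)+K_*(z_1,z_2,z_3)
\]
is negligible. For $a\ne0$ let $\Psi(a)$ be a $(1,m)$-lift, where $m$ is the largest integer with $a\in D_m$. We have shown that the operators in (a) and (b) are negligible.

\emph{Step 3: the operators $Q_l$.} For a finite set $G$ of integers $n$ such that $(\{n\},0)$ occurs in $w_1$, let $w^G$ be obtained by changing those terms to $(\{n\},p_n)$. Put $B_G=\Phi(\sigma(w^G))-\Phi(\sigma(w_1))$. If $G\subset(l,\infty)$, this is a $(1,l)$-lift of $p_G$. By continuity at the points $w^G$ we may choose $S=\{s_1<s_2<\cdots\}$ so that
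\[
\|(B_{G\cup\{s_{k+1}\}}-B_G)x_i\|\le2^{-k}\quad\text{for }i\le k\text{ and }G\subset\{s_1,\ldots,s_k\}.
\]
For $l\ge m_0$ the operators $B_{S\cap(l,n]}$ then converge strongly, as $n\to\infty$, to some $Q_l$. We have $\|Q_l\|\le C$ and $Q_l\to0$ strongly. Negligibility is preserved by strong limits and by bounded factors on the right, so the operators in (c) are negligible.

Finally, $\|K\|_n\le\de$ implies $\|AK\|\le\|A|_{F_n}\|(\|K\|+\de)+C\de$, and $\|A|_{F_n}\|\to0$ uniformly as $m\to\infty$.
\end{proof}

\subsection{Infinite matrices}
Let $(E_{nk})_{n,k}$ be the matrix units of $\LL(E)$.

\begin{thm}\label{matrices}
Let $X$ be separable and infinite dimensional and let $\varrho:\LL(E)\to\Cal(X)$ be a homomorphism such that the idempotents $p_n=\varrho(E_{nn})$ satisfy (A). Then $X$ has a complemented copy of $E$.
\end{thm}

\begin{proof}
Let $D$ be the image of the finite rational matrices of norm at most one. Block diagonal sums witness (B), so Proposition \ref{lifting} applies. Put $\eta=1/(16C^2)$ and choose $\e_i>0$ with $\sum_i3C^{2i}\e_i\le\eta$. Choose $m_1<m_2<\cdots$ so that $m_i$ works for $\e_i$ and $\Lambda_i=2^{-i}\mathbb Z\cap[-1,1]$. Then choose $n_1<n_2<\cdots$ in $S$ with $n_i>m_{i+1}$. Write $e_{ik}=\varrho(E_{n_in_k})$ and $P_i=Q_{m_i}$, and define
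\begin{align*}
U_1&=I,&U_{i+1}&=\Psi(e_{i+1,i})U_i,&A_i&=P_1\cdots P_i\Psi(e_{ii})U_i,\\
V_1&=\Psi(e_{11}),&V_{i+1}&=V_i\Psi(e_{i,i+1}),&B_i&=V_i\Psi(e_{ii}).
\end{align*}
Let $h$ be finitely supported with $h_i\in\Lambda_i$ and $\|h\|_E\le1$. The columns $c_i=\sum_{k\ge i}h_ke_{ki}$ lie in $D_{m_i}$ and satisfy $c_i=h_ie_{ii}+c_{i+1}e_{i+1,i}$. Using (a), (b), and (c) in turn,
\[
\|P_i\Psi(c_i)-h_iP_i\Psi(e_{ii})-P_iP_{i+1}\Psi(c_{i+1})\Psi(e_{i+1,i})\|\le3C\e_i.
\]
Multiply by $P_1\cdots P_{i-1}$ on the left and by $U_i$ on the right, and sum over $i$. The sum telescopes and gives
\begin{equation}\label{columns}
\Big\|P_1\Psi\Big(\sum_kh_ke_{k1}\Big)-\sum_ih_iA_i\Big\|\le\eta.
\end{equation}
If instead $\|h\|_{E^*}\le1$, the rows $r_i=\sum_{k\ge i}h_ke_{ik}$ satisfy $r_i=h_ie_{ii}+e_{i,i+1}r_{i+1}$. The last factor of $V_i$ has the form $\Psi(c)$ with $c\in D_{m_i}$. So (a) and (b) give $\|V_i\Psi(r_i)-h_iB_i-V_{i+1}\Psi(r_{i+1})\|\le2C^{i}\e_i$, and hence
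\begin{equation}\label{rows}
\Big\|V_1\Psi\Big(\sum_kh_ke_{1k}\Big)-\sum_ih_iB_i\Big\|\le\eta.
\end{equation}
In particular $(A_i)_i$ and $(B_i)_i$ are bounded. Rounding each $h_i$ towards zero, we deduce that $\|\sum h_iA_i\|\le C'\|h\|_E$ and $\|\sum h_iB_i\|\le C'\|h\|_{E^*}$ for some $C'$ and all finitely supported real $h$.

By \eqref{columns} and \eqref{rows}, $B_iA_i$ is within $3C^2\eta$ of $V_1\Psi(e_{1i})P_1\Psi(e_{i1})$. By (c) and (b) the latter is within $\eta$ of $V_1^2$. Thus $\|B_iA_i-V_1^2\|\le1/4$. Since $V_1^2$ lifts a non-zero idempotent, there are unit vectors $x$ and $f$ with $|f(V_1^2x)|\ge3/4$. Apply Lemma \ref{criterion} to $x_i=A_ix$ and $f_i=f\circ B_i$.
\end{proof}

\subsection{Algebras of type II$_1$}
A \emph{Clifford sequence} is a sequence $(c_k)_k$ of anticommuting self-adjoint unitaries. It satisfies $(\sum h_kc_k)^2=\|h\|_2^2$ for real $h$. By repeated halving, every von Neumann algebra that is of type II$_1$ or properly infinite contains one. The next lemma goes back to \cite{HK,Ka}. We recall the proof because $\de$ must not depend on the group.

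\begin{lem}\label{stability}
For all $C,\eta>0$ there is $\de>0$ with the following property. Let $\Theta$ be a separably valued Borel map from a compact metrizable group to a Banach algebra, with $\|\Theta(g)\|\le C$ and $\|\Theta(gh)-\Theta(g)\Theta(h)\|\le\de$. Then there is a continuous multiplicative map $\pi$ with $\sup_g\|\pi(g)-\Theta(g)\|\le\eta$.
\end{lem}

\begin{proof}
Implied constants depend only on $C$. Functional calculus gives an idempotent $e=\Theta(1)+O(\de)$. Replace $\Theta$ by $e\Theta e=\Theta+O(\de)$ and work in the corner of $e$. There each $\Theta(g)$ is invertible, with inverse of norm $O(1)$. Put $R(g,h)=\Theta(gh)\Theta(h)^{-1}-\Theta(g)=O(\de)$ and
\[
\Theta'(g)=\int\Theta(gh)\Theta(h)^{-1}\,dh=\Theta(g)+O(\de).
\]
This map is continuous. Integrating the identity
\[
\Theta(gg'h)\Theta(h)^{-1}=\big(\Theta(g)+R(g,g'h)\big)\big(\Theta(g')+R(g',h)\big)
\]
gives $\Theta'(gg')-\Theta'(g)\Theta'(g')=O(\de^2)$. Iterate. For small $\de$ the bounds for the maps and their inverses never double, and the iterates converge uniformly to a multiplicative map at distance $O(\de)$ from $\Theta$.
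\end{proof}

\begin{thm}\label{twoone}
If $X$ is separable and there is a bounded projection $P$ from $X^{**}$ onto $X$, then $\Cal(X)$ is not isomorphic to a von Neumann algebra of type II$_1$.
\end{thm}

\begin{proof}
Suppose otherwise and identify $\Cal(X)$ with such an algebra $\M$, equipped with its $C^*$-norm. Choose non-zero projections $p_n$ with sum $1$, and a Clifford sequence in each $p_n\M p_n$. Let $D$ consist of the elements of norm at most $4$ in the $\Q$-algebra generated by all these sequences. Then (A) and (B) hold. Take $\Psi$ and $C$ from Proposition \ref{lifting}. Fix $\eta<1/2$, small in terms of $C$ and $\|P\|$, and let $\de\le\eta$ be given by Lemma \ref{stability} for $C^2$ and $\eta$.

Let $q$ be a large integer, $\Lambda=q^{-1}\mathbb Z\cap[-1,1]$, and $\e=1/q$. Fix $n$ larger than a corresponding $m$. On $D'=D\cap p_n\M p_n$ define $\Theta(a)=\Psi(p_n)\Psi(a)$. Whenever the arguments are in $D'$ and $\la\in\Lambda$,
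\[
\|\Theta(\la a+b)-\la\Theta(a)-\Theta(b)\|\le\e,\qquad\|\Theta(ab)-\Theta(a)\Theta(b)\|\le2C\e.
\]
Using $\la=1/q$ we see that $\|a-b\|\le4/q$ implies $\|\Theta(a)-\Theta(b)\|\le2C^2/q$.

Let $(c_k)_k$ be the Clifford sequence of $p_n\M p_n$ and let $\mathcal B$ be the unit ball of the closed real algebra it generates. For $a\in\mathcal B\setminus D'$ let $\Theta(a)$ be the value of $\Theta$ at the first element of $D'$ within $1/q$ of $a$. If $q$ is large enough, then
\[
\|\Theta(ab)-\Theta(a)\Theta(b)\|\le\de,\qquad\|\Theta(sa+tb)-s\Theta(a)-t\Theta(b)\|\le\de
\]
for all $a,b\in\mathcal B$ and all $s,t\in[-1,1]$ with $sa+tb\in\mathcal B$.

Let $G_N\subset\mathcal B$ be the compact group generated by the unit sphere of the real span of $c_1,\ldots,c_N$. Lemma \ref{stability} gives a continuous multiplicative $\pi_N$ on $G_N$ within $\eta$ of $\Theta$. If $c,c'$ are orthonormal in this span, then $g_t=(\cos t)p_n+(\sin t)cc'$ is a one-parameter subgroup of $G_N$. The Fourier coefficients of $t\mapsto\pi_N(g_t)$ are idempotents. Those of index other than $\pm1$ have norm at most $\eta+\de<1$, so they vanish. Thus $\pi_N(g_t)=(\cos t)\pi_N(p_n)+(\sin t)\pi_N(cc')$. Multiplying by $\pi_N(c)$ on the left,
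\[
\pi_N\big((\cos t)c+(\sin t)c'\big)=(\cos t)\pi_N(c)+(\sin t)\pi_N(c').
\]
It follows that $\|\sum_{k\le N}h_k\pi_N(c_k)\|\le(C^2+1)\|h\|_2$ for real $h$.

Take unit vectors $x,f$ with $|f(\Theta(p_n)x)|\ge3/4$. Let $x_k^{**}\in X^{**}$ and $f_k\in X^*$ be the weak$^*$ limits of $\pi_N(c_k)x$ and $f\circ\pi_N(c_k)$ along a free ultrafilter, and put $x_k=Px_k^{**}$. Both $(x_k)_k$ and $(f_k)_k$ have upper $\ell_2$-estimates. Moreover $\|x_k-\Theta(c_k)x\|\le\eta\|P\|$, $\|f_k-f\circ\Theta(c_k)\|\le\eta$, and $\|\Theta(c_k)^2-\Theta(p_n)\|\le\eta$. So $|f_k(x_k)|\ge1/2$ if $\eta$ was small enough. Lemmas \ref{criterion} and \ref{corner} give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{C} and \ref{D}]
A von Neumann algebra that is not finite has a properly infinite corner, and this contains a normal unital copy of $\LL(\ell_2)$. If $Z$ has a complemented copy of $E$, then $\LL(E)$ is a corner of $\LL(Z)$. After passing to the corresponding complemented subspace of $X$, Theorem \ref{C} follows from Theorem \ref{matrices} and Lemma \ref{corner}.

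For Theorem \ref{D} we may likewise assume that $\Cal(X)\simeq\LL(\ell_1)$, so that $X$ is non-separable. The coordinate embeddings $s_i$ and coordinate maps $t_i$ of $\ell_1\equiv\ell_1(\ell_1)$ satisfy the assumptions of Proposition \ref{nonseparable} with $p=1$. This contradicts Lemma \ref{corner}.
\end{proof}

\begin{proof}[Proof that (iii) and (iv) each imply (i) in Theorem \ref{A}]
If (i) fails, pass to a corner and assume that $\M$ is of type II$_1$ or properly infinite. The assumptions on the space pass to complemented subspaces. Separable spaces are excluded by Theorems \ref{C} and \ref{twoone}. Non-separable reflexive spaces are excluded by Lemma \ref{corner} and Proposition \ref{nonseparable}, applied with $p=2$ and with $s_i=t_i=c_i$ a Clifford sequence.
\end{proof}

\section{The definition of the space $\X$}\label{definition}

It remains to prove that (i) implies (ii) in Theorem \ref{A}. Operations and inequalities between scalar sequences are coordinate-wise, and $c_{00}^+$ denotes the finitely supported non-negative sequences. We write $\xi\le_\e\zeta$ if $\|(\xi-\zeta)^+\|_2\le\e$. For vectors $(v_n)_n$ and a finite non-empty set $F$ we put $v_F=|F|^{-1/2}\sum_{n\in F}v_n$.

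\subsection{Almost orthogonal subsets of $\ell_2$}
Let $\nu_0=1$ and $\nu_s=(2\nu_{s-1})^{s+1}$. Consider the mixed Tsirelson norm \cite{S,AD} on real $c_{00}$ given by
\[
\|y\|_T=\max\Big\{\|y\|_\infty,\ \sup_{s\ge1}2^{-s}\|y\|_{[\nu_s]}\Big\},\qquad\|y\|_{[k]}=\max\sum_{l=1}^k\|I_ly\|_T.
\]
The last maximum is over intervals $I_1<\cdots<I_k$, and $Iy$ is the restriction of $y$ to $I$. This norm is $1$-unconditional. Following \cite{OS}, for $s\ge1$ set
\[
\mathcal A_s=\big\{\sqrt{yf}:\ y,f\in c_{00}^+,\ \|y\|_{[\nu_{s-1}]}\le1,\ \langle f,\cdot\rangle\le2^{-s}\|\cdot\|_{[\nu_s]}\big\}.
\]
Let $h=\sqrt{yf}\in\mathcal A_s$ and $h'=\sqrt{y'f'}\in\mathcal A_{s'}$ with $s<s'$. Then
\begin{equation}\label{orthogonal}
\|h\|_2\le1,\qquad\|h\|_\infty\le2^{-s/2},\qquad\langle h,h'\rangle\le\big(\langle f,y'\rangle\langle f',y\rangle\big)^{1/2}\le2^{-s/2}.
\end{equation}
Hence a sum of $k$ vectors from distinct sets $\mathcal A_s$ has norm at most $\sqrt{6k}$. Therefore, for $\xi\in\ell_2$ and $\de>0$,
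\begin{equation}\label{counting}
\#\{s:\langle h,\xi\rangle>\de\text{ for some }h\in\mathcal A_s\}\le6\|\xi\|_2^2/\de^2.
\end{equation}

\subsection{The ambient module}
Fix a finite type I algebra $\M$ with separable predual. Then $\M=\M_a\oplus\M_c$, where one summand may be absent. Here $\M_a$ is a finite or countable product of matrix algebras and $\M_c=\prod_dL_\infty(\Omega_d;\mathbb M_d)$, where the sets $\Omega_d$ partition a non-atomic standard probability space $(\Omega,\mu)$.

Let $H$ be the $\ell_2$-sum of the matrix algebras of $\M_a$ with their Hilbert--Schmidt norms, and let $H_k$ be the sum of the first $k$ of them (all of them, if there are fewer). The algebra $\M_a$ acts on $H$ by left multiplication. A \emph{section} is a measurable function $y$ on $\Omega$ with values in $\mathbb C^d$ on $\Omega_d$, and $|y|$ is its pointwise Euclidean norm. Let $B_\infty$ be the set of sections with $|y|\le1$.

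Let $\mathcal V$ consist of all $x=((x(k))_k,x_c)$, where $x(k)\in H_k$ and $x_c$ is a section lying in every $L_p$, $p<\infty$. Put $r_1=2$ and $r_k=4\cdot2^{kr_{k-1}}$, and define
\[
\beta_k(x)=\|x(k)\|_H+2^{-k}\|x_c\|_{L_{r_k}},\qquad\rho(x)=\sum_k\beta_k(x)\in[0,\infty].
\]
The seminorms $\beta_k$ make $\mathcal V$ a Fr\'echet space. It is an $\M$-module and $\beta_k(ax)\le\|a\|\beta_k(x)$. Fix a countable $\Q[i]$-linear space $\mathcal G$ of continuous functionals that separates the points of $\mathcal V$. For a functional $g$ write
\[
\tau_g(x)=\sup\{|g(ax)|:a\in\M,\ \|a\|\le1\}.
\]
For $g\in\mathcal G$ this is a continuous seminorm on $\mathcal V$.

\subsection{The norm}
Set $n_0=M_1=1$ and, for $j\ge1$,
\[
\theta_j=100^{-j}n_{j-1}^{-2},\qquad n_j=(jM_j/\theta_j)^2,\qquad M_{j+1}=2n_jM_j,\qquad\eta_j=n_j^{-2}.
\]
With $\theta=(\theta_j)_j$ we have $\|\theta\|_1\le1/99$, $\sum_{l>j}\theta_l\le\eta_j/99$, and $\sum_jM_j/n_j\le1/2$.

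Let $\mathcal T_j$ be the tree of sequences in $\mathcal G$ of length less than $n_j$, the trees for different $j$ being regarded as disjoint. Choose an injection $s_j:\mathcal T_j\to\N$ with $2^{-s_j(t)/2}\le\eta_j$. For $t\in\mathcal T_j$ let $\mathcal C_t$ consist of the members of $\mathcal A_{s_j(t)}$ that are supported in $(j,\infty)$.

Given a sequence $N=(N_j)_j$ of functions from $\mathcal V$ to $[0,\infty]$, put
\[
\|x\|=\|N(x)\|_2,\qquad\|x\|_t=\sup_{h\in\mathcal C_t}\langle h,N(x)\rangle.
\]
The \emph{nodes} of a sequence $(g_i)_{i=1}^{n_j}$ in $\mathcal G$ are $t_i=(g_1,\ldots,g_{i-1})\in\mathcal T_j$, $1\le i\le n_j$. The sequence is \emph{$j$-special} if $|g_i(x)|\le\|x\|_{t_i}+\eta_j\|x\|$ for all $i$ and all $x\in\mathcal V$.

\begin{prp}
There is $N$ such that $N_j\le\beta_j+2^{-j}\rho$ and
\begin{equation}\label{norm}
N_j(x)=\beta_j(x)+\theta_j\sup\Big\{\sum_{i=1}^{n_j}\tau_{g_i}(x):(g_i)_i\text{ is }j\text{-special}\Big\}
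\end{equation}
for all $j\in\N$ and $x\in\mathcal V$.
\end{prp}

\begin{proof}
The sequences $N$ with $N_j\le\beta_j+2^{-j}\rho$ form a complete lattice, and the right side of \eqref{norm} is increasing in $N$. For such $N$ we have $\|N(x)\|_1\le2\rho(x)$. By \eqref{orthogonal}, each member $g$ of a $j$-special sequence satisfies $\tau_g\le4\eta_j\rho$. So the right side is at most $\beta_j+2^{-j}\rho$, and the Knaster--Tarski theorem provides a fixed point.
\end{proof}

Fix such an $N$ and define $\X=\{x\in\mathcal V:\|x\|<\infty\}$. By \eqref{norm}, each $N_j$ is a lower semicontinuous extended seminorm with $N_j\ge\beta_j$ and $N_j(ax)\le N_j(x)$ for $\|a\|\le1$. Hence $\X$ is a Banach space, $\M$ acts contractively on it, and $\|x\|\le2\rho(x)$. The decomposition of $\M$ gives $\X=\X_a\oplus\X_c$. If two sections satisfy $|x|\le|y|$, then $x=ay$ with $\|a\|\le1$, and so $N(x)\le N(y)$.

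\subsection{Basic properties of $\X$}
Write $R_j(x)=(\sum_{l\ge j}N_l(x)^2)^{1/2}$. For a $j$-special sequence and $x\in\X$,
\begin{equation}\label{special}
\tau_{g_i}(x)\le\|x\|_{t_i}+\eta_j\|x\|,\qquad\|x\|_{t_i}\le R_{j+1}(x).
\end{equation}
Thus $R_l(x)\le\beta_l(x)+2n_lR_{l+1}(x)+\|x\|/n_l$. Multiplying by $M_l$ and summing over $l<j$ gives
\begin{equation}\label{tail}
\|x\|\le2M_j\Big(R_j(x)+\sum_{l<j}\beta_l(x)\Big).
\end{equation}
For finite $D\subset\mathcal T_j$ let $\tau_D$ be the sum of $\tau_g$ over the finitely many $g$ that occur in members of $D$. If $i<i'$ and $t_{i'}\in D$, then $g_i$ is one of these. Treating separately the last $i$ with $t_i\in D$, we get
\begin{equation}\label{root}
\sum_{i:\,t_i\in D}\tau_{g_i}(x)\le n_j\tau_D(x)+2\|x\|.
\end{equation}

\section{The Calkin algebra of $\X$}\label{calkin}

Here we complete the proofs of Theorems \ref{A} and \ref{B}, using the following statement from the later sections.

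\begin{thm}[Proposition \ref{reflexive} and Theorem \ref{final}]
The space $\X$ is separable and reflexive, and every $T\in\LL(\X)$ has the form $a+K$ with $a\in\M$ and $K$ compact.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
Clearly (ii) implies (iii) and (iv), so it remains to verify (ii) for $\X$. A non-zero $a\in\M$ is not compact on $\X$. Indeed, if its atomic part is non-zero, take $v\in\bigcup_kH_k$ with $av\neq0$ and apply $a$ to the copies of $v$ in different coordinates. Otherwise take $y\in B_\infty$ with $ay\ne0$ and apply $a$ to the products of $y$ with the Rademacher functions.

The map $a\mapsto[a]$ is thus a contractive algebra isomorphism of $\M$ onto $\Cal(\X)$. It preserves spectral radii, so $\|a\|^2\le\|[a^*a]\|\le\|a\|\,\|[a]\|$. Hence it is isometric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $\M=L_\infty[0,1]$ the space $\X=\X_c$ is a Banach function space. Let $T=a+K$ map $\X$ into the closed span of disjoint functions with supports $B_n$, and let $B_0$ be the complement of their union. Each $1_{B_n}T$, $n\ge0$, has rank at most one. So $1_{B_n}a$ is compact, and therefore zero. Thus $a=0$ and $T$ is compact.
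\end{proof}

\section{Vanishing sequences}\label{vanishing}

\begin{dfn}
A sequence $(x_n)_n$ in $\X$ is \emph{vanishing} if it is bounded and $\lim_n\beta_k(x_n)=0$ for every $k$. A sequence $(g_n)_n$ in $\X^*$ is \emph{escaping} if $|g_n(x)|\le\langle u_n,N(x)\rangle$ for all $x\in\X$, where $u_n\in c_{00}^+$, $\sup_n\|u_n\|_2<\infty$, and $\min\supp u_n\to\infty$.
\end{dfn}

Both classes are linear spaces, and they are stable under $x_n\mapsto a_nx_n$ and $g_n\mapsto g_n\circ a_n$ for bounded $(a_n)_n$ in $\M$. Escaping sequences are weak$^*$ null. A bounded sequence in $\X_c$ is bounded in every $L_p$, $p<\infty$, so it is vanishing as soon as it tends to zero in measure.

By a gliding hump argument in $\ell_2$, every bounded sequence in $\X$ has a subsequence with
\begin{equation}\label{hump}
\|N(x_n)-\xi-\zeta_n\|_2\to0.
\end{equation}
Here $\xi$ is the coordinate-wise limit of $N(x_n)$, and the $\zeta_n$ are restrictions of $N(x_n)$ to successive finite intervals.

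\begin{lem}\label{escape}
Let $(x_n)_n$ be vanishing. Each of the following implies $\|x_n\|\to0$.
\begin{itemize}
\item[(i)] The set $\{N(x_n):n\in\N\}$ is relatively compact in $\ell_2$.
\item[(ii)] $g_n(x_n)\to0$ for every escaping sequence $(g_n)_n$.
\end{itemize}
\end{lem}

\begin{proof}
In (i) we may assume that $N(x_n)\to\xi$ in norm. Fix $j$ and $\de>0$. By \eqref{counting} there is a finite $D\subset\mathcal T_j$ such that, for large $n$, $\|x_n\|_t\le2\de$ for all $t\in\mathcal T_j\setminus D$. Since $\tau_D(x_n)\to0$, \eqref{special} and \eqref{root} give $\xi(j)\le\theta_j(3\|\xi\|_2+2n_j\de)$. Thus $\xi\le3\|\xi\|_2\theta$, which forces $\xi=0$.

In (ii) we may assume \eqref{hump}. By the Hahn--Banach theorem there are $g_n$ with $|g_n|\le\langle\zeta_n,N(\cdot)\rangle$ and $g_n(x_n)=\|\zeta_n\|_2^2$. Hence $\zeta_n\to0$ and (i) applies.
\end{proof}

\begin{prp}[Basic inequality]\label{basic}
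Let $(x_n)_n$ be vanishing and suppose that $N(x_n)\le_{\e_n}u_n+\xi$. Here $\e_n\to0$, the $u_n\in c_{00}^+$ are successive, $\xi\ge0$, and $\|u_n\|_2,\|\xi\|_2\le1$. For every $K\in\N$ and $0<\e\le1/2$ there is an infinite $L\subset\N$ with the following property. If $F\subset L$, $1\le k=|F|\le K$, and $x=k^{-1/2}\sum_{n\in F}\pm x_n$, then
\[
\|x\|\le3\qquad\text{and}\qquad N(x)\le_\e u_F+k^{-1/2}\xi+12\theta.
\]
\end{prp}

\begin{proof}
Discarding finitely many terms, assume that $\sqrt K\e_n\le\e/3$. In particular $\|x_n\|\le3$. Choose $J$ with $\sqrt K\|\xi1_{(J,\infty)}\|_2\le\e/3$. The triangle inequality gives $N(x)1_{(J,\infty)}\le_{2\e/3}u_F$.

Fix $j\le J$ and a small $\de>0$. By \eqref{counting}, the sets $\{t\in\mathcal T_j:\|x_n\|_t>\de\}$ have bounded cardinality. On a subsequence they have the form $D\cup D_n$, with $D,D_1,D_2,\ldots$ pairwise disjoint. A node has fewer than $n_j$ predecessors, so for each $n$ only boundedly many $D_m$ contain a predecessor of a node of $D_n$. By Ramsey's theorem we may assume that no chain meets two of the sets $D_n$.

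Let $(g_i)_i$ be $j$-special, with nodes $t_i$. Choose $m\in F$ such that these nodes avoid $D_n$ for all $n\in F\setminus\{m\}$, and let $x'$ be $x$ with its $m$-th term removed. If $t_i\notin D$, then $\|x'\|_{t_i}\le\sqrt K\de$. By \eqref{special},
\[
\tau_{g_i}(x)\le k^{-1/2}\tau_{g_i}(x_m)+\sqrt K\de+\eta_j(\|x\|+3).
\]
Together with \eqref{root} this yields
\[
N_j(x)\le k^{-1/2}\max_{m\in F}N_j(x_m)+3\theta_j(\|x\|+1)+\beta_j(x)+n_j\tau_D(x)+n_j\sqrt K\de.
\]
If $\de$ is small and $\min F$ is large, then
\[
N_j(x)\le k^{-1/2}\xi(j)+3\theta_j(\|x\|+1)+\e/(3J).
\]
Doing this for $j=1,\ldots,J$ produces $L$ such that $N(x)\le_\e u_F+k^{-1/2}\xi+3(\|x\|+1)\theta$. Taking $\ell_2$-norms gives $\|x\|\le3$, and the result follows.
\end{proof}

In view of \eqref{hump} we obtain the following.

\begin{cor}\label{upper}
If $(x_n)_n$ is a vanishing sequence in the unit ball and $k\in\N$, then there is $F$ with $|F|=k$ such that $\|\sum_{n\in F}\pm x_n\|\le3\sqrt k$ for all signs. In particular, vanishing sequences are weakly null.
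\end{cor}

The next lemma is a splitting of Kadec--Pe\l czy\'nski type.

\begin{lem}\label{splitting}
Every bounded sequence in $\X$ has a subsequence of the form $x+y_n+z_n$, where $x\in\X$, $(z_n)_n$ is vanishing, and $\lim_{R\to\infty}\limsup_n\dist(y_n,RB_\infty)=0$.
\end{lem}

\begin{proof}
A bounded sequence in $\X_a$ has a subsequence converging in $\mathcal V$. Its limit is in $\X$ by lower semicontinuity. So it suffices to consider a bounded sequence $(x_n)_n$ in $\X_c$.

For $R\in\N$ put $x_n^R=1_{\{|x_n|\le R\}}x_n$. Then $N(x_n^R)\le RN(e)$, where $e$ is a section with $|e|=1$. Order intervals of $\ell_2$ are compact, so we may assume that $N(x_n^R)\to\xi^R$ in norm for every $R$. The vectors $\xi^R$ increase and are bounded, so they converge in norm. If $R_n\to\infty$ slowly enough and $y_n=x_n^{R_n}$, then $N(y_n)$ converges in norm.

The sequence $z_n=x_n-y_n$ tends to zero in measure, so it is vanishing. For any $R_n'\to\infty$ the sequence $1_{\{|y_n|>R'_n\}}y_n$ is vanishing and satisfies Lemma \ref{escape} (i). Hence it is norm null, which proves the last assertion.
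\end{proof}

\begin{prp}\label{reflexive}
The space $\X$ is reflexive and separable, and $\mathcal G$ is norm dense in $\X^*$. A sequence in $B_\infty$ that is weakly null in $L_2$ is weakly null in $\X$.
\end{prp}

\begin{proof}
On $B_\infty$, convergence in $L_2$ implies convergence in $\X$, because $\|\cdot\|\le2\rho$. Applying Mazur's theorem to every subsequence proves the last assertion. It follows that $B_\infty$ is weakly compact in $\X$. By Grothendieck's lemma, the sequence $(y_n)_n$ of Lemma \ref{splitting} is relatively weakly compact. Together with Corollary \ref{upper} this shows that $\X$ is reflexive. Since $\mathcal G$ separates points, it is dense in $\X^*$, and so $\X$ is separable.
\end{proof}

\section{Exact pairs and dependent sequences}\label{dependent}

\subsection{Flat vectors and rapidly increasing sequences}
The two lemmas below are a finitary form of the argument of \cite{OS}, and the second one uses the rapidly increasing sequences of \cite{S}. We give proofs because Proposition \ref{basic} requires a bound, fixed in advance, on the number of terms.

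A vector is \emph{$k$-flat} if it equals $\sqrt{yf}$, where $y,f\in c_{00}^+$ have the same support, $\|y\|_T\le1$, $\|y\|_{[k]}\le2$, and $\|f\|_{T^*}\le1$.

\begin{lem}\label{flat}
For every $k\ge2$ there is $K(k)$ with the following property. If $u_1<\cdots<u_{K(k)}$ are $\ell_2$-normalized vectors in $c_{00}^+$, then there are $F$ with $|F|\ge k$ and a $k$-flat vector $b$ with $\supp b=\supp u_F$ and $\|u_F-b\|_2\le1/k$.
\end{lem}

\begin{proof}
For a probability vector $v\in c_{00}^+$ let $\mathcal E(v)$ be the maximum of $\sum_iv(i)\log f(i)$ over $f\ge0$ supported on $\supp v$ with $\|f\|_{T^*}\le1$. Let $f_v$ attain it. Differentiating along the segment from $f_v$ to any other such $f$ gives $\langle f,v/f_v\rangle\le1$. So $y_v=v/f_v$ satisfies $\|y_v\|_T\le1$.

Choose $s$ with $k^{sk^2}\le\nu_s$, and put $d=sk^2$ and $K(k)=k^d$. For $0\le l\le d$ let $\mathcal E_l$ be the mean of $\mathcal E(u_F^2)$ over the partition of $[1,k^d]$ into intervals $F$ of length $k^l$. Since $\|2^{-s}\sum_if_{u_i^2}\|_{T^*}\le1$, we have $\mathcal E_d\ge\mathcal E_0-s$. Hence $\mathcal E_l\ge\mathcal E_{l-1}-k^{-2}$ for some $l\ge1$. So there is an interval $F$ of length $k^l$, divided into equal intervals $F_1,\ldots,F_k$, such that $v=u_F^2$ and $v_i=u_{F_i}^2$ satisfy
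\[
\mathcal E(v)\ge k^{-1}\sum_i\mathcal E(v_i)-k^{-2}.
\]
Let $y=k^{-1}\sum_iy_{v_i}$ and $b=\sqrt{yf_v}$. Given $k$ successive intervals, there are fewer than $2k$ pairs consisting of one of them and a support $\supp v_i$ that meets it. Thus $b$ is $k$-flat, and $\|b\|_2\le1$. On $\supp v_i$ we have $(b/u_F)^2=f_v/f_{v_i}$. Using $\log t\le t-1$,
\[
\langle u_F,b\rangle-1\ge\sum v\log(b/u_F)=\frac12\Big(\mathcal E(v)-k^{-1}\sum_i\mathcal E(v_i)\Big)\ge-\frac1{2k^2}.
\]
Therefore $\|u_F-b\|_2^2\le k^{-2}$.
\end{proof}

\begin{lem}\label{ris}
Let $(b_k)_k$ be successive, with $b_k$ being $k$-flat, and let $s\ge1$. Then every infinite set of indices contains a set $F$ with $|F|=\nu_s$ and $b_F\in3\mathcal A_s$.
\end{lem}

\begin{proof}
Write $\nu=\nu_s$ and $\kappa=\nu_{s-1}$. Recursively choose $\nu$ terms $\sqrt{y_if_i}$ of the sequence and integers $s=s_0<s_1<\cdots<s_\nu$ such that
\[
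\|y_i\|_{[\nu_{s_{i-1}}]}\le2,\qquad\|y_1+\cdots+y_i\|_1\le2^{s_i}.
\]
Put $y=\sum_iy_i$. For an interval $I$ let $c(I)$ be the number of supports $\supp y_i$ that meet it. Let $r\ge s$ and consider $2^{-r}\|Iy\|_{[\nu_r]}$. The terms with $s_i\le r$ contribute at most $1$ in total. Each term with $s_{i-1}\ge r$ contributes at most $2^{1-s}$. There is at most one other term, and it contributes at most $1$. Hence
\[
\|Iy\|_T\le\max\big\{2+2^{1-s}c(I),\ \tfrac12\|Iy\|_{[\kappa]}\big\}.
\]
Any $k$ successive intervals satisfy $\sum_lc(I_l)\le\nu+k$. Consequently
\[
\|y\|_{[k]}\le3k+2^{1-s}\nu+\tfrac12\|y\|_{[k\kappa]}\qquad\text{and}\qquad\|y\|_{[k]}\le\nu+k.
\]
Apply the first inequality $s$ times, starting from $k=\kappa$, and then the second one. This gives $\|y\|_{[\kappa]}\le7\kappa^{s+1}+5\cdot2^{-s}\nu\le9\cdot2^{-s}\nu$. The vectors $2^sy/(9\nu)$ and $2^{-s}\sum_if_i$ now witness $b_F/3\in\mathcal A_s$.
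\end{proof}

\subsection{Dependent sequences}
If $(x_n)_n$ is vanishing and $(g_n)_n$ is escaping, then
\begin{equation}\label{cross}
\tau_g(x_n)\to0\quad\text{for }g\in\X^*,\qquad\tau_{g_n}(x)\to0\quad\text{for }x\in\X.
\end{equation}
The first assertion holds because $(a_nx_n)_n$ is weakly null for bounded $(a_n)_n$. The second one follows from $\tau_{g_n}(x)\le\langle u_n,N(x)\rangle$.

\begin{prp}\label{key}
Let $(x_n)_n$ be vanishing, let $(g_n)_n$ be escaping, and assume that $\tau_{g_n}(x_n)\to0$. For every $\e>0$ there is $c\in c_{00}^+$ with $\|c\|_2=1$ and
\[
\Big(1+\Big\|\sum_nc_nx_n\Big\|\Big)\Big\|\sum_nc_ng_n\Big\|<\e.
\]
\end{prp}

\begin{proof}
We may rescale and pass to subsequences. By \eqref{hump} and \eqref{cross} we may thus assume that there are successive $\ell_2$-normalized $u_n\in c_{00}^+$ and $\xi\ge0$, $\|\xi\|_2\le1$, with
\[
|g_n|\le\langle u_n,N(\cdot)\rangle,\qquad N(x_n)\le_{1/n}u_n+\xi.
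\]
We may also assume that $\sum_{k,l}\tau_{g_k}(x_l)<\infty$ and that $\sum_n\beta_l(x_n)<\infty$ for every $l$. For $c\in c_{00}^+$ write $x[c]=\sum c_nx_n$, and define $g[c]$ and $u[c]$ likewise. Fix $j$ and write $\eta=\eta_j$.

\emph{Step 1: exact pairs.} We claim that for every $t\in\mathcal T_j$ there is an $\ell_2$-normalized $c\in c_{00}^+$, with $\min\supp c$ arbitrarily large, and there is $h\in\mathcal C_t$ such that
\begin{equation}\label{exact}
N(x[c])\le_\eta u[c]+24\theta,\qquad\|u[c]-3h\|_2\le\eta.
\end{equation}
For each $k\ge2$ apply Proposition \ref{basic} with $K(k)$ and $1/k$, and then Lemma \ref{flat}. We obtain successive sets $F_k$ with $|F_k|\ge k$ and $k$-flat vectors $b_k$ such that $x_k'=x_{F_k}$ and $u_k'=u_{F_k}$ satisfy
\[
N(x_k')\le_{2/\sqrt k}u_k'+12\theta,\qquad\supp b_k=\supp u_k',\qquad\|u_k'-b_k\|_2\le1/k.
\]
The sequence $(x_k')_k$ is vanishing. Let $s=s_j(t)$ and apply Proposition \ref{basic} to this sequence, with $12\theta$ in place of $\xi$, $K=\nu_s$, and $\e=\eta$. By Lemma \ref{ris}, the resulting set contains sets $F$, as far out as we wish, with $|F|=\nu_s$ and $h=b_F/3\in\mathcal A_s$. If $\min F$ is large, then $h\in\mathcal C_t$ and $\|u'_F-b_F\|_2\le\eta$. The vector $c=\nu_s^{-1/2}\sum_{k\in F}|F_k|^{-1/2}1_{F_k}$ proves the claim.

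From \eqref{exact} and \eqref{orthogonal} we deduce
\begin{equation}\label{exact2}
\begin{gathered}
|g[c]|\le3\|\cdot\|_t+\eta\|\cdot\|,\qquad\|x[c]\|\le2,\qquad N(x[c])1_{(j,\infty)}\le_{2\eta}u[c],\\
\|x[c]\|_{t'}\le6\eta\quad\text{for }t'\in\mathcal T_j\setminus\{t\}.
\end{gathered}
\end{equation}

\emph{Step 2: the dependent sequence.} Choose $m$ with
\[
\sum_{k,l>m}\tau_{g_k}(x_l)\le\eta,\qquad\sum_{l\le j}\sum_{n>m}\beta_l(x_n)\le1.
\]
We define successive vectors $c^1,\ldots,c^{n_j}$, supported in $(m,\infty)$, and $f_1,\ldots,f_{n_j}\in\mathcal G$. At stage $i$ apply Step 1 to $t_i=(f_1,\ldots,f_{i-1})$ to get $c^i$. Then use the density of $\mathcal G$ to choose $f_i$ with $\|f_i-g[c^i]/3\|\le\eta/2$. By \eqref{exact2} the sequence $(f_i)_i$ is $j$-special, so $\|\sum_if_i\|\le1/\theta_j$. With $c=n_j^{-1/2}\sum_ic^i$ we obtain
\[
\|g[c]\|\le3n_j^{-1/2}(\theta_j^{-1}+n_j\eta)\le6/(jM_j).
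\]
It remains to estimate $x=x[c]$. By \eqref{exact2} and the choice of $m$,
\[
\|x\|\le2\sqrt{n_j},\qquad R_{j+1}(x)\le2,\qquad\tau_{f_i}(x)\le2\eta\sqrt{n_j}.
\]
Let $(f_i')_i$ be any $j$-special sequence. Before the first index at which it differs from $(f_i)_i$ we have $\tau_{f_i'}(x)\le2\eta\sqrt{n_j}$. At that index, \eqref{special} gives $\tau_{f_i'}(x)\le2+2\eta\sqrt{n_j}$. After it, the nodes differ from all of $t_1,\ldots,t_{n_j}$, so \eqref{special} and \eqref{exact2} give $\tau_{f_i'}(x)\le8\eta\sqrt{n_j}$. The total is at most $3$, and hence $N_j(x)\le\beta_j(x)+1$.

Now \eqref{tail} yields $\|x\|\le8M_j$. The product in the statement is thus at most $54/j$, and $j$ was arbitrary.
\end{proof}

\begin{cor}\label{local}
Under the assumptions of Proposition \ref{key}, $g_n(Tx_n)\to0$ for every $T\in\LL(\X)$.
\end{cor}

\begin{proof}
Otherwise we may assume that $g_n(Tx_n)\to\la\ne0$. Both sequences are weakly null, so on a subsequence
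\[
\sup_n|g_n(Tx_n)-\la|+\sum_{n\ne m}|g_n(Tx_m)|\le|\la|/2.
\]
Then $|\la|/2\le\|T\|\,\|\sum c_nx_n\|\,\|\sum c_ng_n\|$ for all $\ell_2$-normalized $c\in c_{00}^+$. This contradicts Proposition \ref{key}.
\end{proof}

\section{The multiplication-plus-compact property}\label{operators}

\subsection{Operators on vanishing sequences}

\begin{lem}\label{signs}
Let $(y_n)_n$ be weakly null in $\X$ and not vanishing. There are $\de>0$ and an infinite $L$ such that, for every $k$ and every $F\subset L$ with $|F|=r_k$, some choice of signs gives $\|\sum_{n\in F}\pm y_n\|\ge\de2^{-k}r_k$.
\end{lem}

\begin{proof}
The spaces $H_k$ are finite dimensional, so the sections $(y_n)_c$ do not tend to zero in measure. Hence there are $d$, $\de>0$, and an infinite $L$ such that $\|\phi_n\|_{L_1}\ge2\de$ for $n\in L$, where $\phi_n$ is a fixed real coordinate of $1_{\Omega_d}(y_n)_c$. With $r=r_k$, the average over signs of $|\sum_F\pm\phi_n|^r$ is pointwise at least $2^{-r}(\sum_F|\phi_n|)^r$. So some choice of signs gives $\|\sum_F\pm\phi_n\|_{L_r}\ge\de r$. Now use $\|\cdot\|\ge\beta_k$.
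\end{proof}

Since $2^{-k}\sqrt{r_k}\to\infty$, comparing this with Corollary \ref{upper} gives the following.

\begin{cor}\label{preserve}
Every $T\in\LL(\X)$ maps vanishing sequences to vanishing sequences.
\end{cor}

\begin{prp}\label{global}
For every $T\in\LL(\X)$ there is $a\in\M$ such that $\|(T-a)x_n\|\to0$ for every vanishing sequence $(x_n)_n$.
\end{prp}

\begin{proof}
By Corollary \ref{preserve} and Lemma \ref{escape} (ii), it is enough to achieve $g_n((T-a)x_n)\to0$ for all vanishing $(x_n)_n$ and escaping $(g_n)_n$. If $(\chi_n)_n$ are central projections of $\M$, then $g_n\circ\chi_n$ annihilates $\M(1-\chi_n)x_n$. So Corollary \ref{local} gives
\begin{equation}\label{offdiagonal}
g_n\big(\chi_nT(1-\chi_n)x_n\big)\to0.
\end{equation}
We may therefore treat $\X_c$ and $\X_a$ separately.

\emph{The non-atomic part.} Let $T$ act on $\X_c$. The group $U$ of measurable functions $\Omega\to\{-1,1\}$ is abelian, so it has an invariant mean. By reflexivity we may define $a\in\LL(\X_c)$ as the weak mean of the operators $uTu$, $u\in U$. It commutes with $U$, and hence with $L_\infty(\Omega)$.

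By evaluating $a$ on the constant coordinate sections of each $\Omega_d$, we see that it acts by a measurable matrix function on the bounded sections supported in finitely many $\Omega_d$. These are dense in $\X_c$ by Lemma \ref{escape} (i). The matrix function is essentially bounded by $\|a\|$, since otherwise $|ay|\ge\la|y|$ for some $\la>\|a\|$ and some such section $y\ne0$. Thus $a\in\M_c$.

Choose $u_n=2\chi_n-1\in U$ with $|g_n((T-a)x_n)|\le|g_n((T-u_nTu_n)x_n)|+1/n$. Since
\[
T-u_nTu_n=2\chi_nT(1-\chi_n)+2(1-\chi_n)T\chi_n,
\]
the conclusion follows from \eqref{offdiagonal}.

\emph{The atomic part.} Let $T$ act on $\X_a$. We compare with test vectors having the same matrix coefficients, as is done in \cite{LS}. Let $\iota_k:H\to\X_a$ place the orthogonal projection of a vector onto $H_k$ in the $k$-th coordinate. The operators $v\mapsto(T\iota_kv)(k)$ on $H$ have norm at most $2\|T\|$. They converge in the weak operator topology, along some infinite set $L$, to an operator $a$.

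We claim the following. Let $(x_n)_n\subset\X_a$ be vanishing, $(g_n)_n$ escaping, and $(v_n)_n$, $(w_n)_n$ bounded in $\bigcup_kH_k$. Then
\begin{equation}\label{probe}
\sup_{b\in\M_a,\,\|b\|\le1}|g_n(bx_n)-\langle bv_n,w_n\rangle|\to0\quad\text{implies}\quad g_n(Tx_n)-\langle av_n,w_n\rangle\to0.
\end{equation}
Indeed, put $x_n'=\iota_{k_n}v_n$ and $g_n'(x)=\langle x(k_n),w_n\rangle$, where $k_n\in L$ increases and $v_n,w_n\in H_{k_n}$. These sequences are vanishing and escaping respectively. If $k_n$ increases fast enough, then by \eqref{cross} each of
\[
\tau_{g_n}(x_n'),\quad\tau_{g_n'}(x_n),\quad g_n(Tx_n'),\quad g_n'(Tx_n),\quad g_n'(Tx_n')-\langle av_n,w_n\rangle
\]
tends to zero. Corollary \ref{local}, applied to $x_n+x_n'$ and $g_n-g_n'$, gives \eqref{probe}.

Let $u$ be a unitary in the commutant of $\M_a$ and let $v,w\in\bigcup_kH_k$. Note that $u$ preserves each $H_k$. Apply \eqref{probe} to the vectors $\iota_kuv$ and the functionals $x\mapsto\langle x(k),uw\rangle$, $k\in L$, with $v_n=v$ and $w_n=w$. We get $\langle auv,uw\rangle=\langle av,w\rangle$. By the bicommutant theorem, $a\in\M_a$.

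Finally take any vanishing $(x_n)_n$ in $\X_a$ and escaping $(g_n)_n$. By Lemma \ref{escape} (i) there are central projections $z_n$, with $z_n\M_a$ finite dimensional, such that $\|x_n-z_nx_n\|\to0$. By polar decomposition, the functional $b\mapsto g_n(bz_nx_n)$ equals $b\mapsto\langle bv_n,w_n\rangle$ for some $v_n,w_n\in\bigcup_kH_k$, where $\|v_n\|^2=\|w_n\|^2$ is its norm. Now \eqref{probe} gives $g_n(Tx_n)-g_n(ax_n)\to0$.
\end{proof}

\subsection{Operators on oscillating sequences}
We use a theorem of D.~J.~Aldous and D.~H.~Fremlin \cite{AF}: a bounded sequence in real $L_1$ with no norm convergent subsequence has a subsequence $(\phi_n)_n$ such that $\|\sum c_n\phi_n\|_{L_1}\ge\de\|c\|_2$ for some $\de>0$ and all finitely supported real $c$.

\begin{prp}\label{compact}
If $S\in\LL(\X)$ maps every vanishing sequence to a norm null sequence, then $S$ is compact.
\end{prp}

\begin{proof}
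By Lemma \ref{splitting} it suffices to show that $S(B_\infty)$ is relatively compact. If it is not, there is a sequence $(y_n)_n$ in $B_\infty$, weakly null in $L_2$ and hence in $\X$, with $\inf_n\|Sy_n\|>0$. Passing to an almost orthogonal subsequence, we may assume that $\|\sum_{n\in F}\pm y_n\|_{L_2}^2\le4|F|$ for all finite $F$ and all signs.

We first show that $(Sy_n)_n$ is vanishing. Consider any vectors $w_k=r_k^{-1}\sum_{n\in F_k}\pm y_n$ with $|F_k|=r_k$, $k\ge2$. Then $|w_k|\le1$ and $\|w_k\|_{L_2}^2\le4/r_k$. For $l<k$ it follows that
\[
\|w_k\|_{L_{r_l}}\le(4/r_k)^{1/r_{k-1}}=2^{-k}.
\]
Hence $\rho(w_k)\le3\cdot2^{-k}$. The sequence $(2^kw_k)_k$ is therefore bounded in $\X$, and it is null in $L_2$. So it is vanishing and $2^k\|Sw_k\|\to0$. By Lemma \ref{signs}, $(Sy_n)_n$ must be vanishing.

By Lemma \ref{escape} (ii), after passing to a subsequence, there is an escaping sequence $(g_n)_n$ with $\inf_n|g_n(Sy_n)|>0$. Since $\|\cdot\|\le2\rho$, we have $\sup_{y\in B_\infty}\|1_By\|\to0$ as $\mu(B)\to0$. Thus the functionals $g_n\circ S$, restricted to bounded sections, are represented by uniformly integrable sections $\psi_n$. These are weakly null in $L_1$, their $L_1$-norms are bounded below, and
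\[
\Big\|\sum_nc_n\psi_n\Big\|_{L_1}\le2\|S\|\Big\|\sum_nc_ng_n\Big\|.
\]
By uniform integrability, some real coordinate of $1_{\Omega_d}\psi_n$, for some fixed $d$, does not tend to zero in $L_1$. By the Aldous--Fremlin theorem, a subsequence of $(g_n)_n$ satisfies a lower $\ell_2$-estimate for real coefficients. This contradicts Proposition \ref{key} with $x_n=0$.
\end{proof}

Propositions \ref{global} and \ref{compact} yield the result that was used in Section \ref{calkin}.

\begin{thm}\label{final}
For every $T\in\LL(\X)$ there is $a\in\M$ such that $T-a$ is compact.
\end{thm}

\section{Remarks and problems}\label{problems}

\begin{rmk}
Section \ref{obstructions} does not use the separability of the predual. It also provides $C^*$-algebras that are not Calkin algebras of any space. Let $\M$ be of type II$_1$ or properly infinite, with $|\M|>2^{\mathfrak c}$. If $\M\simeq\Cal(X)$, then $|X|>\mathfrak c$, which Proposition \ref{nonseparable} and Lemma \ref{corner} rule out.
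\end{rmk}

\begin{rmk}
The projection $P$ enters the proof of Theorem \ref{twoone} only in its last paragraph. Without it one obtains a copy of $\ell_2$ in $X^{**}$ that lies close to $X$, and we do not know how to move it into $X$.
\end{rmk}

\begin{problem}
Is some factor of type II$_1$ isomorphic to the Calkin algebra of a separable Banach space?
\end{problem}

\begin{rmk}
By Theorem \ref{C} and Proposition \ref{nonseparable}, a space with Calkin algebra $\LL(\ell_2)$ would have to be non-separable, non-reflexive, and of cardinality $\mathfrak c$.
\end{rmk}

\begin{problem}
Is it consistent that $\LL(\ell_2)$ is a Calkin algebra?
\end{problem}

\end{document}
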